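\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Convergence of the fractional Yamabe flow]{Smooth convergence of the fractional Yamabe flow without a positive mass assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fractional Yamabe flow of order $\gamma\in(0,1)$ on the conformal infinity of a Poincar\'e--Einstein manifold $(X^{n+1},g_+)$, $n\ge2$, with $\lambda_1(g_+)>\frac{n^2}4-\gamma^2$. We first show that every smooth initial metric gives a unique smooth solution for all times. We then show that this solution always converges in $C^\infty$ to a metric of constant fractional curvature. Earlier convergence theorems for general $\gamma$ assumed either local conformal flatness or the fractional positive mass conjecture. We replace these hypotheses by Ricci comparison in $X$, which provides bubbles that are exact subsolutions of the fractional Yamabe equation.
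\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hamilton's Yamabe flow deforms a metric on a closed manifold by
\[
\partial_tg=-(R_g-r_g)\,g,
\]
where $r_g$ is the mean value of the scalar curvature $R_g$. Its convergence was established in increasing generality in \cite{Ch,Ye,SS,B1,B2}. The last three papers rely on the positive mass theorem. On the conformal infinity $M^n$ of a Poincar\'e--Einstein manifold $(X^{n+1},g_+)$, the conformal Laplacian belongs to the family of conformally covariant operators $P^g_\gamma$ of Graham and Zworski \cite{GZ}. The problem of making the fractional curvature $Q^g_\gamma=P^g_\gamma1$ constant is studied in \cite{CG,GQ,KMW,MN}, among other places.

\subsection{The fractional flow}
Throughout the paper $n\ge2$ and $\gamma\in(0,1)$. The fractional Yamabe flow is
\begin{equation}\label{flow}
\partial_tg=-(Q^g_\gamma-q^g_\gamma)\,g,\qquad
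q_\gamma^g=\mathrm{vol}_g(M)^{-1}\int_MQ^g_\gamma\,d\mu_g .
\end{equation}
It preserves the volume, so the volume-dependent factor used in \cite{DSV} only changes the unit of time. We write $Y_\gamma$ for the infimum of $q^g_\gamma$ over the unit volume metrics of the conformal class.

Jin and Xiong \cite{JX1} introduced the flow and proved its convergence on the sphere. Daskalopoulos, Sire and V\'azquez \cite{DSV} constructed global mild and weak solutions when the fractional curvature is nonnegative. They obtained smooth convergence when, in addition, $M$ is locally conformally flat with positive Yamabe constant. Chan, Sire and Sun \cite{CSS} proved convergence for $Y_\gamma>0$ under a bound on the initial energy, assuming the fractional positive mass conjecture. The closest result to ours is due to An, Chan and Ho \cite{ACH}, who removed the energy bound but still assume that conjecture. Both \cite{CSS} and \cite{ACH} state the smoothness of the flow as an expectation. For the boundary mean curvature flow, which is related to $\gamma=\frac12$, see Almaraz \cite{Al}.

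\subsection{Main results}
Our standing hypothesis, whose terms are recalled in Section~\ref{s2}, is the following.

\smallskip
\noindent{\bf(H)} {\sl $(X^{n+1},g_+)$ is a connected asymptotically hyperbolic manifold with conformal infinity $(M,[g_0])$ and $\lambda_1(g_+)>\frac{n^2}4-\gamma^2$. If $\gamma\ge\frac12$, the mean curvature $H$ of $M$ vanishes.}
\smallskip

\begin{theorem}\label{exist}
Assume {\rm(H)}. For every smooth $g(0)\in[g_0]$, the flow \eqref{flow} has a unique smooth solution on $M\times[0,\infty)$.
\end{theorem}

\begin{theorem}\label{conv}
Assume {\rm(H)}, and assume that $g_+$ is Poincar\'e--Einstein or, more generally, that $\Ric_{g_+}\ge-ng_+$. For every smooth $g(0)\in[g_0]$ there are a smooth metric $g_\infty\in[g_0]$ with constant $Q_\gamma^{g_\infty}$ and a number $\kappa>0$ such that
\[
\|g(t)-g_\infty\|_{C^\ell}\le C_\ell\,(1+t)^{-\kappa}\qquad\text{for all }\ell\in\mathbb N,\ t\ge0 .
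\]
If $Y_\gamma\le0$, the same holds without any assumption on $\Ric_{g_+}$.
\end{theorem}

We add some comments.

\noindent(i) A Poincar\'e--Einstein manifold has $H=0$, so the spectral condition is then the only hypothesis. It is the usual condition under which $P_\gamma$ has a maximum principle \cite{GQ}. The bound is printed as $\frac{n^2}2-\gamma^2$ in the main theorems of \cite{DSV,CSS,ACH}. We read this as $\frac{n^2}4-\gamma^2$, because $\lambda_1\le\frac{n^2}4$ always holds. When $\lambda_1=\frac{n^2}4-\gamma^2$ the scattering operator has a pole.

\noindent(ii) By Lee's theorem \cite{Lee}, the spectral condition is automatic for a Poincar\'e--Einstein manifold whose conformal infinity has nonnegative classical Yamabe constant. Hence Theorem~\ref{conv} removes both local conformal flatness and the sign of the initial curvature from \cite[Theorem 1.2]{DSV}. Theorem~\ref{exist} includes, for smooth metrics, the case of negative curvature left open there.

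\noindent(iii) Compared with \cite{ACH}, Theorem~\ref{conv} drops the positive mass conjecture and the sign of $Y_\gamma$, and the convergence is in $C^\infty$. We do not prove that conjecture; the argument does not need it.

\subsection{The fast diffusion equation and the method}
Put
\[
a=\frac n2-\gamma,\quad s=\frac n2+\gamma,\quad N=\frac sa,\quad
\nu=\frac n{2\gamma}=\frac{N+1}{N-1},\quad \Lambda=\frac{\Gamma(s)}{\Gamma(a)},
\]
and write $P=P^{g_0}_\gamma$, $Q_0=P1$, $\cE(f,h)=\int fPh$ and $\cE(f)=\cE(f,f)$. Unmarked integrals and the $L^\beta$ norms $\|\cdot\|_\beta$ are taken on $(M,g_0)$, and $\|\cdot\|$ is the norm of $H^\gamma(M)\subset L^{N+1}(M)$. Let $g=u^{2/a}g_0$. After multiplying the metric and the time by constants, \eqref{flow} becomes
\begin{equation}\label{fd}
\partial_tu^N=-Pu+q\,u^N,\qquad \int u^{N+1}=1,\qquad q(t)=\cE(u(t)).
\end{equation}
Equivalently $Nu_t=(q-Q)u$, where $Q=Q_\gamma^g=u^{-N}Pu$.

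As in \cite{CSS,ACH}, we follow Brendle's plan \cite{B1} of proving a \L ojasiewicz inequality that remains valid when bubbles form. The difference lies in the bubbles. To each $z\in X$ we attach a function $w_z$ on $M$, the renormalized boundary value of $e^{-a\,\mathrm{dist}(z,\cdot)}$, and we prove that
\begin{equation}\label{key}
Pw_z\le\Lambda w_z^N,\qquad\int w_z^{N+1}\le|\Sn| .
\end{equation}
These inequalities have no error terms. They control the energy of each bubble and also all interactions between bubbles, so no expansion of a Green function is required.

The boundary value of the distance function was used as a test function by Dutta and Javaheri \cite{DJ} and by Li, Qing and Shi \cite{LQS}. Wang and Zhou \cite{WZ} used it to bound $Y_\gamma$ by the relative volume of $X$, and the interior subsolution in Section~\ref{s23} is theirs. For the conformal Laplacian in dimension three, the analogue of \eqref{key} is in the work of Mazurowski, Wang, Yao and Zhou \cite{MWYZ}; see also Loren \cite{Lo}. What we add is the distributional inequality for $P_\gamma$ and its use in the analysis of the flow.

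\section{The fractional operator and its subsolutions}\label{s2}

\subsection{Asymptotically hyperbolic manifolds and scattering}
Let $X$ be the interior of a compact manifold with boundary $M$. A metric $g_+$ on $X$ is asymptotically hyperbolic if, for a defining function $\rho$, the metric $\rho^2g_+$ extends to a smooth metric on $\overline X$ and $|d\rho|_{\rho^2g_+}=1$ on $M$. It is Poincar\'e--Einstein if also $\Ric_{g_+}=-ng_+$. The bottom of the $L^2$ spectrum of $-\Delta_{g_+}$ is denoted by $\lambda_1(g_+)$. Each $g_0$ in the conformal infinity determines a collar $M\times(0,\rho_0)$ on which
\[
g_+=\rho^{-2}(d\rho^2+h_\rho),\qquad h_0=g_0,\qquad
d\mathrm{vol}_{g_+}=\rho^{-n-1}\mathcal J\,d\rho\,d\mu_{g_0}.
\]
The condition $H=0$ means $\partial_\rho\mathcal J=0$ on $M$, and it does not depend on $g_0$. Under (H), both $\mathcal J-1$ and $\rho\partial_\rho\mathcal J$ are therefore $o(\rho^{2\gamma})$.

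Let $L=-\Delta_{g_+}-as$. We use the following results of \cite{GZ,JS}. For $f\in C^\infty(M)$ there is a unique solution $\cP f$ of $L\cP f=0$ with
\begin{equation}\label{poisson}
\cP f=\rho^af+\rho^sSf+o(\rho^s),\qquad Sf\in C^\infty(M).
\end{equation}
The expansion is uniform and may be differentiated by $\rho\partial_\rho$. The operator
\[
P=d_\gamma S,\qquad d_\gamma=2^{2\gamma}\Gamma(\gamma)/\Gamma(-\gamma)<0,
\]
is a self-adjoint classical pseudodifferential operator with principal symbol $|\xi|^{2\gamma}$. If $g=u^{2/a}g_0$, then $P^g_\gamma f=u^{-N}P(uf)$. On the round sphere, filled by hyperbolic space, $P$ acts on spherical harmonics of degree $j$ as multiplication by $\Gamma(j+s)/\Gamma(j+a)$; see \cite{Be,WZ}. These numbers increase with $j$, and the first two are $\Lambda$ and $N\Lambda$.

Standard elliptic theory applies to $P$. In particular, G\aa rding's inequality holds, and solutions of $Pf=h$ gain $2\gamma$ derivatives in the Sobolev and H\"older--Zygmund scales. Off the diagonal $P$ has a smooth symmetric kernel $-K(x,y)$ with $|K|\le Cd(x,y)^{-n-2\gamma}$. (If $M$ is disconnected, put $d=1$ between components.) A pseudodifferential operator $G$ of order $-2\gamma$ has a kernel bounded by $Cd(x,y)^{2\gamma-n}$. So $G$ is bounded on $L^\beta$ for $1\le\beta\le\infty$, and
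\begin{equation}\label{hls}
\|Gf\|_\beta\le C\|f\|_p\qquad\text{if }\ \tfrac1p=\tfrac1\beta+\tfrac1\nu<1,\quad\beta<\infty .
\end{equation}

\subsection{Green's formula and the maximum principle}
Fix a smooth $\chi\ge0$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $\chi_\eps=\chi(\rho/\eps)$, extended by $1$ outside the collar.

\begin{lemma}\label{green}
Let $V\in C(X)$ satisfy $V=\rho^aV_0+\rho^sV_1+o(\rho^s)$ uniformly, with $V_0,V_1\in C(M)$. Then for $f\in C^\infty(M)$,
\[
\lim_{\eps\to0}\int_XV\,L(\chi_\eps\cP f)\,d\mathrm{vol}_{g_+}=2\gamma\int(fV_1-V_0Sf).
\]
\end{lemma}

\begin{proof}
With $v=\cP f$, and primes denoting $\partial_\rho$,
\[
L(\chi_\eps v)=-2\rho^2\chi_\eps'v'-v\big(\rho^2\chi_\eps''+(1-n)\rho\chi_\eps'+\rho^2\chi_\eps'\mathcal J'/\mathcal J\big).
\]
This is supported in $\{\eps\le\rho\le2\eps\}$. Since $a+s=n$, replacing $\mathcal J$ by $1$ and dropping the remainders of $v$ and $V$ changes the integral by $o(1)$. A term $\rho^\alpha$ of $v$ and a term $\rho^\beta$ of $V$ then contribute
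\[
\int_0^\infty\rho^{\alpha+\beta-n}\big((n-1-2\alpha)\chi_\eps'-\rho\chi_\eps''\big)d\rho
=(\beta-\alpha)\int_0^\infty\rho^{\alpha+\beta-n}\chi_\eps'\,d\rho .
\]
This equals $0$ if $\alpha=\beta$, equals $2\gamma$ if $(\alpha,\beta)=(a,s)$, and equals $-2\gamma$ if $(\alpha,\beta)=(s,a)$.
\end{proof}

The next lemma is a quantitative form of the maximum principle of \cite{GQ}.

\begin{lemma}\label{mp}
There is $c_0>0$ such that, if $f\in C^\infty(M)$ attains its minimum at $x_0$, then
\[
Pf(x_0)\le Q_0(x_0)f(x_0)-c_0\int\big(f-f(x_0)\big).
\]
\end{lemma}

\begin{proof}
Subtracting a constant, we may assume $f(x_0)=0$. Suppose that $v$ is smooth on $X$, that $v_+$ has compact support, and that $Lv\le0$ where $v>0$. Testing with $v_+$ and using $\lambda_1>as$ gives $v\le0$. Applied to $-\cP(f+\eps)$, this shows that $\cP f\ge0$. Likewise $\cP1\ge0$.

Let $\Psi$ be smooth on $X$ and equal to $\rho^s+\rho^{s+1/2}$ near $M$. Then
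\[
L\Psi=-(\gamma+\tfrac14)\rho^{s+1/2}+O(\rho^{s+1}),
\]
so $L\Psi\le0$ outside a compact set $X_0$. Lemma~\ref{green}, integration by parts and Harnack's inequality give
\[
2\gamma\int f=\lim_{\eps\to0}\int_X\chi_\eps\,\cP f\,L\Psi\,d\mathrm{vol}_{g_+}\le C\sup_{X_0}\cP f\le C\inf_{X_0}\cP f .
\]
Hence $c(\int f)\Psi\le\cP f$ on $X_0$, with $c>0$ independent of $f$. The first paragraph, applied to $c(\int f)\Psi-\cP(f+\eps)$, extends this inequality to $X$. Evaluating at $(x_0,\rho)$ and letting $\rho\to0$, we get $Sf(x_0)\ge c\int f$. Now multiply by $d_\gamma<0$.
\end{proof}

In particular $K\ge c_0$. A smooth function that vanishes to second order at $x$ is a $C^\sigma$ limit, for $2\gamma<\sigma<2$, of functions vanishing near $x$. Therefore
\[
\big(P(fh)-fPh-hPf+Q_0fh\big)(x)=-\int K(x,y)(f(x)-f(y))(h(x)-h(y))\,dy .
\]
Integrating in $x$, we obtain
\begin{equation}\label{form}
\cE(f,h)=\frac12\iint K(x,y)(f(x)-f(y))(h(x)-h(y))+\int Q_0fh ,
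\end{equation}
which extends to $H^\gamma$ by density. Put $[f]^2=\cE(f)-\int Q_0f^2$, so that $[f]^2+\|f\|_2^2$ is equivalent to $\|f\|^2$. We shall often combine \eqref{form} with the elementary inequality
\begin{equation}\label{sv}
(x-y)(|x|^{\beta-2}x-|y|^{\beta-2}y)\ge\frac{4(\beta-1)}{\beta^2}\big(|x|^{\beta/2}-|y|^{\beta/2}\big)^2,\qquad\beta>1 .
\end{equation}

Since $\cE(|f|)\le\cE(f)$, the operator $P$ has a nonnegative first eigenfunction, which is positive by Lemma~\ref{mp}. We use it as a conformal factor, and so assume from now on that
\begin{equation}\label{sign}
Q_0>0,\quad Q_0\equiv0\quad\text{or}\quad Q_0<0,\qquad\text{according to the sign of }Y_\gamma .
\end{equation}

\begin{lemma}\label{reg}
Let $\bar q\in\RR$. A nonnegative solution $u\in H^\gamma$ of $Pu=\bar qu^N$ is either zero, or smooth and positive.
\end{lemma}

\begin{proof}
We use the Brezis--Kato argument. Let $G=(P+C)^{-1}$ with $C$ large, and let $b=C+\bar qu^{N-1}\in L^\nu$. Then $u=G(b1_{\{u>k\}}u)+G(b1_{\{u\le k\}}u)$, and the last term is bounded. Fix $\beta\ge N+1$. By \eqref{hls}, for large $k$ the map $f\mapsto G(b1_{\{u>k\}}f)$ is a contraction on both $L^{N+1}$ and $L^\beta$. Thus $u\in L^\beta$ for all $\beta<\infty$. It follows that $u\in C^\gamma$, and then that $u\in C^\sigma$ for some $\sigma>2\gamma$.

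Suppose $\min u=0$. Apply Lemma~\ref{mp} to smooth approximations of $u$ and pass to the limit. At some zero $x_0$ of $u$ we find $0=Pu(x_0)\le-c_0\int u$, so $u\equiv0$. If $\min u>0$, elliptic bootstrapping gives smoothness.
\end{proof}

\subsection{Subsolutions from the distance function}\label{s23}
For $z\in X$ let $d_z$ be the $g_+$-distance from $z$. On the collar put $b_z=d_z+\log\rho$. The vertical lines have unit speed in the parameter $\log\rho$, so $b_z(x,\rho)$ is nondecreasing in $\rho$. Define
\begin{equation}\label{wz}
w_z(x)=\lim_{\rho\to0}\Big(\frac{2e^{-d_z(x,\rho)}}\rho\Big)^a=\sup_{0<\rho<\rho_0}\Big(\frac{2e^{-d_z(x,\rho)}}\rho\Big)^a .
\end{equation}

\begin{theorem}\label{sub}
Assume {\rm(H)} and $\Ric_{g_+}\ge-ng_+$. Each $w_z$ is positive and Lipschitz, and the map $z\mapsto w_z\in C(M)$ is continuous. Moreover $\int w_z^{N+1}\le|\Sn|$, and
\begin{equation}\label{subsol}
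\cE(w_z,f)\le\Lambda\int w_z^Nf\qquad\text{for all }0\le f\in H^\gamma(M).
\end{equation}
\end{theorem}

\begin{proof}
{\sc Boundary regularity} (compare \cite{DJ,LQS}). Let $t=-\log\rho$. As quadratic forms, $\nabla^2t=(1+O(\rho))(g_+-dt^2)$. Choose $\rho_1$ so small that $\nabla^2t\ge0$ on $M\times(0,\rho_1]$ and that $z$ lies outside this set. Follow a unit speed minimizing geodesic from $z$ to a point of this set, starting at its last point on $\{\rho=\rho_1\}$. Along it $\ddot t=(1+O(\rho))(1-\dot t^2)\ge0$. Hence $\dot t\ge0$ and
\[
(1-\dot t^2)^{\textstyle\cdot}=-2\dot t\,\big(1+O(e^{-t})\big)(1-\dot t^2).
\]
Integration gives $1-\dot t\le1-\dot t^2\le C\rho^2$, where $C$ may depend on $z$. If $d_z$ is differentiable at the endpoint, then $\dot t=\langle\nabla d_z,\nabla t\rangle$ there. So almost everywhere in $\{\rho<\rho_1\}$,
\[
0\le\rho\,\partial_\rho b_z=\tfrac12|\nabla b_z|^2_{g_+}=1-\dot t\le C\rho^2 .
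\]
Thus $b_z$ is Lipschitz for $\rho^2g_+$, and
\begin{equation}\label{bexp}
b_z(x,\rho)=b_z(x,0)+O(\rho^2),\qquad w_z=\big(2e^{-b_z(\cdot,0)}\big)^a .
\end{equation}
Continuity in $z$ follows from $|b_z-b_{z'}|\le d_z(z')$.

{\sc Volume} (as in \cite{Lo,MWYZ}). Given $\eps>0$, take $\rho_1$ so small that $b_z\le b_z(\cdot,0)+\eps$ for $\rho<\rho_1$. The ball of radius $R$ about $z$ then contains the region $\{e^{b_z(x,0)+\eps-R}<\rho<\rho_1\}$. As $R\to\infty$, this region has volume
\[
(1+o(1))\,\frac{e^{n(R-\eps)}}{2^nn}\int w_z^{N+1}.
\]
By Bishop's theorem the ball has volume at most $(1+o(1))|\Sn|e^{nR}/(2^nn)$. This proves the integral bound.

{\sc The differential inequality.} On hyperbolic space, with the round metric at infinity, we have $\rho=2e^{-r}$, where $r$ is the distance from the centre. There $\cP1$ is a smooth nonnegative radial function $\Phi(r)$, and
\[
(\Phi'\sinh^nr)'=-as\,\Phi\sinh^nr,\qquad
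\Phi(r)=(2e^{-r})^a+\frac\Lambda{d_\gamma}(2e^{-r})^s+o(e^{-sr}).
\]
In particular $\Phi'\le0$. As in \cite{WZ}, put $V=\Phi(d_z)$ on $X$. This function is smooth near $z$. The Laplacian comparison theorem gives $\Delta_{g_+}d_z\le n\coth d_z$ in the sense of distributions, and hence $LV\le0$ in the same sense. By \eqref{bexp} and because $2\gamma<2$,
\[
V=\rho^aw_z+\frac\Lambda{d_\gamma}\rho^sw_z^N+o(\rho^s).
\]
If $f\ge0$ is smooth, then $\chi_\eps\cP f$ is a nonnegative test function. Lemma~\ref{green} therefore yields
\[
\int\Big(\frac\Lambda{d_\gamma}w_z^Nf-w_zSf\Big)\le0 .
\]
Multiplying by $d_\gamma<0$ gives \eqref{subsol} for smooth $f$. Since $w_z\in H^1\subset H^\gamma$, the general case follows by density.
\end{proof}

Taking $f=w_z$ in \eqref{subsol} shows that the family $(w_z)_{z\in X}$ is bounded in $H^\gamma$.

\section{Smooth solutions and proof of Theorem \ref{exist}}

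Let $u$ solve \eqref{fd} from time $t_0$ on, and let $\lambda(t)=\exp(-\frac1N\int_{t_0}^tq)$. Define a new time by $d\tau=\lambda^{N-1}dt$ and $\tau(t_0)=0$. Then $U=\lambda u$ solves the unnormalized equation
\begin{equation}\label{un}
\partial_\tau U^N=-PU .
\end{equation}
Conversely, $U$ determines $u$ through $\lambda=\|U\|_{N+1}$. We write $\omega=NU^{N-1}$. Spatial regularity will always be deduced from regularity in time by means of
\begin{equation}\label{boot}
P\,\partial_\tau^jU=-\partial_\tau^{j+1}(U^N),\qquad j\ge0 .
\end{equation}

\subsection{Short time existence}

\begin{lemma}\label{short}
For smooth $U_0>0$, equation \eqref{un} has a unique smooth positive solution with $U(0)=U_0$ on some interval $[0,T)$.
\end{lemma}

\begin{proof}
Fix $\sigma>\frac n2+2$. Consider two positive solutions that are continuous with values in $H^\sigma$. Their difference $h$ satisfies $\omega h_\tau+Ph=bh$ with $b$ and $\omega_\tau$ bounded. Gronwall's lemma for $\int\omega h^2$ gives uniqueness in this class.

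The elliptic operator $A_0=\frac1NU_0^{1-N}P$ is self-adjoint and bounded below on $L^2(U_0^{N-1}d\mu_{g_0})$, and the powers of $A_0+C$ define the Sobolev norms. Expanding in eigenfunctions, we see that the solution of $h_\tau+A_0h=f$, $h(0)=0$, satisfies
\[
\|h\|_*:=\|h\|_{L^2(0,T;H^{\sigma+2\gamma})}+\|h_\tau\|_{L^2(0,T;H^\sigma)}\le C\|f\|_{L^2(0,T;H^\sigma)},
\]
uniformly for $T\le1$. Also $\sup_\tau\|h\|_{H^\sigma}\le T^{1/2}\|h\|_*$.

Following Angenent \cite{An}, we introduce a parameter $\alpha$ near $1$ and solve $\partial_\tau U_\alpha^N=-\alpha PU_\alpha$. For $U_\alpha=U_0+h$ this reads
\[
h_\tau+A_0h=\tfrac1N\big(U_0^{1-N}-\alpha(U_0+h)^{1-N}\big)Ph-\tfrac\alpha N(U_0+h)^{1-N}PU_0 .
\]
Recall that $H^\sigma$ is an algebra. For small $T$, on the ball $\{\|h\|_*\le1,\ h(0)=0\}$, the right side is a smooth function of $(\alpha,h)$ with values in $L^2(0,T;H^\sigma)$. Its norm and its Lipschitz constant in $h$ are $O(T^{1/2}+|\alpha-1|)$. The contraction principle gives a solution that depends smoothly on $\alpha$.

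Let $U=U_1$. By uniqueness $U_\alpha(\tau)=U(\alpha\tau)$, so $U\in C^\infty((0,T);H^\sigma)$. Repeated use of \eqref{boot} shows that $U$ is smooth for $\tau>0$. The construction works for every large $\sigma$ on some time interval, so $U$ is continuous at $\tau=0$ in every Sobolev norm. The equation then gives smoothness up to $\tau=0$.
\end{proof}

\subsection{Pointwise bounds}
For $g=u^{2/a}g_0$ let $\cL_gf=P^g_\gamma f-Qf=u^{-N}(P(uf)-fPu)$. Lemma~\ref{mp}, applied to $u(f-\min f)$, shows that $\cL_gf\le0$ at a minimum point of $f$. By \eqref{form},
\begin{equation}\label{formg}
\int h\,\cL_gf\,d\mu_g=\frac12\iint K(x,y)u(x)u(y)(f(x)-f(y))(h(x)-h(y)).
\end{equation}
Differentiating $Q=u^{-N}Pu$ and $q=\cE(u)$ along \eqref{fd} gives
\begin{equation}\label{evol}
NQ_t=-\cL_gQ+(N-1)Q(Q-q),\qquad q'=-\frac2NF^2,
\end{equation}
where $F=\big(\int(Q-q)^2d\mu_g\big)^{1/2}$.

\begin{lemma}\label{point}
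A smooth solution of \eqref{fd} satisfies, with constants independent of time,
\[
|q|\le C,\qquad Q\ge-C,\qquad u_t\le Cu,\qquad\min u\ge c\,(\max u)^{-N}.
\]
\end{lemma}

\begin{proof}
The function $q$ is nonincreasing, and $q\ge\int Q_0u^2\ge-C$. Since $\min Q\le q$, \eqref{evol} shows that $\min Q$ is nondecreasing as long as it is negative. This gives the second bound, and the third follows from $Nu_t=(q-Q)u$.

The volume constraint implies $\min u\le C$. At a minimum point of $u$ we thus have $Pu=Qu^N\ge-C\min u$, and Lemma~\ref{mp} gives $\int u\le C\min u$. Finally, $1=\int u^{N+1}\le(\max u)^N\int u$.
\end{proof}

\subsection{Higher order estimates}
The first step of the next proof adapts the curvature estimates of \cite{SS,B1}. The idea of estimating all time derivatives before any space derivative was used for the local fast diffusion equation in \cite{JX2}.

\begin{lemma}\label{higher}
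Let $U$ be a smooth solution of \eqref{un} on $M\times[0,T]$, and let $Q=U^{-N}PU$. Suppose that $A^{-1}\le T\le A$, $A^{-1}\le U\le A$ and $Q\ge-A$. Then $\|U(T)\|_{C^\ell}\le C(\ell,A)$ for every $\ell$.
\end{lemma}

\begin{proof}
Say that a function is \emph{controlled} in a space-time norm if, for each $\delta>0$, its norm on $M\times[\delta,T]$ has a bound that depends on $U$ only through $A$. Below, differential inequalities are integrated after multiplication by a cutoff in time that vanishes on $[0,\delta/2]$ and equals $1$ on $[\delta,T]$.

\emph{Step 1: the curvature.} Let $R=Q+A+1\ge1$ and $d\mu=U^{N+1}d\mu_{g_0}$. Along \eqref{un} we have $NQ_\tau=-\cL_gQ+(N-1)Q^2$ and $N\partial_\tau d\mu=-(N+1)Q\,d\mu$. By \eqref{formg} and \eqref{sv}, for $\beta\ge1$,
\[
N\frac d{d\tau}\int R^\beta d\mu+c_\beta[R^{\beta/2}]^2\le(N-1)(\beta-\nu)\int R^{\beta+1}d\mu+C\int R^\beta d\mu ,
\]
where $c_1=0$ and $c_\beta>0$ for $\beta>1$. Since $\int QU^N=\int Q_0U$, the function $R$ is controlled in $L^1$. For $1\le\beta<\nu$, the inequality turns control in $L^\beta$ into control in $L^{\beta+1}$. As $\nu>1$, it follows that $R$ is controlled in $L^2$ and in $L^\nu$. Taking $\beta=\nu$, we control $R^{\nu/2}$ in $L^2_\tau H^\gamma$. By Sobolev's inequality,
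\[
\Theta(\tau):=\|R\|^\nu_{\nu(N+1)/2}\quad\text{is controlled in }L^1_\tau .
\]

\emph{Step 2: a linear estimate.} Let $v$ be a smooth solution of
\begin{equation}\label{lin}
\omega v_\tau+Pv=bv+f,\qquad|b|\le CR .
\end{equation}
Suppose that $v$ is controlled in $L^2$ and that $f$ is controlled in every $L^\beta$, $\beta<\infty$. We claim that $v$ is controlled in every $L^\beta$.

Let $\beta\ge2$ and $h=|v|^{\beta/2}$. Multiply \eqref{lin} by $|v|^{\beta-2}v$. Using $|\omega_\tau|\le CR$, \eqref{form} and \eqref{sv}, we get
\[
\frac d{d\tau}\int\omega h^2+c\|h\|^2\le C\int Rh^2+C\int|f|^\beta .
\]
The inequalities of H\"older and Young give
\[
\int Rh^2\le\Theta^{1/\nu}\|h\|_{N+1}^{2-2/\nu}\|h\|_2^{2/\nu}\le\eps\|h\|^2+C_\eps\Theta\|h\|_2^2 .
\]
If $v$ is controlled in $L^\beta$, Gronwall's lemma therefore controls $h$ in $L^\infty_\tau L^2\cap L^2_\tau H^\gamma$. Since $\int h^{2+2/\nu}\le\|h\|_{N+1}^2\|h\|_2^{2/\nu}$, this controls $v$ in $L^{\beta(1+1/\nu)}$. Iteration proves the claim.

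\emph{Step 3: time derivatives.} Let $v_j=\partial_\tau^jU$. The function $v_1=-QU/N$ is controlled in $L^2$, and it solves \eqref{lin} with $b=-\omega_\tau$ and $f=0$. So $v_1$, and with it $R$, is controlled in every $L^\beta$. In the situation of Step 2, $bv+f$ is now controlled in $L^2$. Multiplying \eqref{lin} by $v_\tau$ gives
\[
\int\omega v_\tau^2+\frac d{d\tau}\cE(v)\le C\int(bv+f)^2 .
\]
The same equation multiplied by $v$ controls $v$ in $L^\infty_\tau L^2\cap L^2_\tau H^\gamma$. Hence $v_\tau$ is controlled in $L^2$.

For $j\ge2$, the function $v_j$ solves \eqref{lin} with $b=-(j+1)\omega_\tau$. Here $f$ is a polynomial in $v_1,\dots,v_{j-1}$ whose coefficients are smooth functions of $U$. By induction, every $v_j$ is controlled in every $L^\beta$. Since $\partial_\tau v_j=v_{j+1}$, it is controlled in $L^\infty_\tau L^\beta$ as well.

\emph{Step 4: space derivatives.} By \eqref{boot} with $\beta$ large, all $v_j$, $j\ge0$, are controlled in $L^\infty_\tau C^\gamma$. If they are all controlled in the H\"older--Zygmund space $L^\infty_\tau C_*^\sigma$, then so are the right sides of \eqref{boot}. Hence they are all controlled in $L^\infty_\tau C_*^{\sigma+2\gamma}$, and the lemma follows by induction.
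\end{proof}

\subsection{Proof of Theorem \ref{exist}}
Lemma~\ref{short} gives a unique maximal smooth solution of \eqref{fd} on an interval $[0,T)$. Suppose $T<\infty$. By Lemma~\ref{point}, $u$ is bounded above and away from zero, $q$ is bounded, and $Q$ is bounded below. Apply Lemma~\ref{higher} to the unnormalized solutions attached to the intervals $[t-T/2,t]$. It bounds $u(t)$, and hence $u_t$, in every $C^\ell$ as $t\to T$. So $u(t)$ has a smooth positive limit, and Lemma~\ref{short} continues the solution beyond $T$. This is a contradiction. \qed

\section{Convergence and proof of Theorem \ref{conv}}

For $\bar q\in\RR$ put
\[
J(u)=\frac12\cE(u)-\frac{\bar q}{N+1}\int|u|^{N+1},\qquad\cG(u)=Pu-\bar qu^N .
\]
The convergence rests on the following inequality.

\begin{theorem}\label{loj}
Assume {\rm(H)}. Let $u_k>0$ be smooth and bounded in $H^\gamma$, with $J(u_k)\to J_\infty$ and $\delta_k:=\|\cG(u_k)\|_{(N+1)/N}\to0$. Suppose that one of the following holds:
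\begin{itemize}
\item[(a)] $\Ric_{g_+}\ge-ng_+$, $Q_0>0$ and $\bar q>0$;
\item[(b)] $u_k$ converges in $C^\infty$ to a positive function.
\end{itemize}
Then there are $\theta\in(0,1)$ and $C$ such that $J(u_k)-J_\infty\le C\delta_k^{1+\theta}$ along a subsequence.
\end{theorem}

We first deduce Theorem~\ref{conv} and then prove Theorem~\ref{loj}.

\subsection{From the inequality to convergence}
By Lemmas~\ref{point} and~\ref{higher}, a bound
\begin{equation}\label{sup}
\sup_{M\times[0,\infty)}u<\infty
\end{equation}
implies that $u(t)$ is bounded away from zero and bounded in every $C^\ell$, uniformly in $t$.

\smallskip
\noindent{\sc The bound \eqref{sup} when $Y_\gamma\le0$.}
We argue as Ye \cite{Ye} does for $\gamma=1$. By Lemma~\ref{mp}, $Pu\le Q_0u$ at a minimum of $u$, and $Pu\ge Q_0u$ at a maximum. Since $Q_0\le0$, for almost every $t$ we have
\[
N\frac d{dt}\log\frac{\max u}{\min u}\le(\max|Q_0|)(\max u)^{1-N}-(\min|Q_0|)(\min u)^{1-N}.
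\]
By \eqref{sign}, the right side is nonpositive once $\max u/\min u$ exceeds a fixed constant. So this ratio is bounded, and the volume constraint gives \eqref{sup}.

\smallskip
\noindent{\sc Finite length.}
Now let $Y_\gamma$ have any sign. Take $\bar q=\lim_{t\to\infty}q(t)$ and $e(t)=q(t)-\bar q\ge0$. Then $u(t)$ is bounded in $H^\gamma$, and $J(u(t))$ exceeds its limit by $e/2$. By H\"older's inequality,
\[
\|\cG(u)\|_{(N+1)/N}=\|Q-\bar q\|_{L^{(N+1)/N}(d\mu_g)}\le F+e .
\]
We claim that for some $\theta\in(0,1)$,
\begin{equation}\label{eF}
e(t)\le F(t)^{1+\theta}\qquad\text{for all large }t .
\end{equation}
Otherwise there are $t_k\to\infty$ with $e(t_k)>F(t_k)^{1+1/k}$, and this forces $F(t_k)\to0$. Theorem~\ref{loj} applies to a subsequence of $u(t_k)$. Indeed, (a) holds if $Y_\gamma>0$, because $\bar q\ge Y_\gamma$, and (b) holds along a subsequence if $Y_\gamma\le0$, by \eqref{sup}. So at these times $e\le C(F+e)^{1+\theta}$, and hence $e\le CF^{1+\theta}$. For large $k$ this contradicts the choice of $t_k$.

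If $e$ vanishes at some time, the flow is stationary afterwards. Otherwise \eqref{evol} and \eqref{eF} give
\[
e'\le-c\,e^{2/(1+\theta)},\qquad-\big(e^{\theta/(1+\theta)}\big)'\ge cF .
\]
In both cases $\int_t^\infty F\le Ct^{-\theta/(1-\theta)}$ for large $t$. Since $\|\partial_tu^{(N+1)/2}\|_2=\frac{N+1}{2N}F$, there is $u_\infty\ge0$ such that
\begin{equation}\label{rate}
\big\|u(t)^{(N+1)/2}-u_\infty^{(N+1)/2}\big\|_2\le C(1+t)^{-\theta/(1-\theta)} .
\end{equation}

\smallskip
\noindent{\sc The bound \eqref{sup} in general.}
By \eqref{rate}, $\int_{\{u>k\}}u^{N+1}\to0$ as $k\to\infty$, uniformly in $t$. Fix $\beta\ge1$ and put $h=u^{(\beta+1)/2}$ and $y=\int u^{N+\beta}$. Then
\[
y=\int u^{N-1}h^2\le\Big(\int_{\{u>k\}}u^{N+1}\Big)^{1/\nu}\|h\|_{N+1}^2+Ck^{N+\beta}\le\eps\|h\|^2+C_\eps .
\]
Multiplying \eqref{fd} by $u^\beta$ and using \eqref{form} and \eqref{sv}, we get $y'+c\|h\|^2\le Cy+C$. Hence $y'+y\le C$. So $u(t)$ is bounded in every $L^\beta$, uniformly in $t$.

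For $t\ge1$, both $\tilde u=\int_{t-1}^tu$ and
\[
P\tilde u=u(t-1)^N-u(t)^N+\int_{t-1}^tq\,u^N
\]
are therefore uniformly bounded in every $L^\beta$. By elliptic regularity $\tilde u$ is uniformly bounded. Since $u_t\le Cu$, we have $u(t)\le C\tilde u$. This proves \eqref{sup}.

Interpolating between \eqref{rate} and the uniform $C^\ell$ bounds, we find that $u_\infty$ is smooth and positive, and that $\|u(t)-u_\infty\|_{C^\ell}\le C_\ell(1+t)^{-\theta}$. Since $F$ is integrable, the limit metric has constant curvature $\bar q$. This proves Theorem~\ref{conv}, given Theorem~\ref{loj}. \qed

\subsection{Concentration}
We need a decomposition of Struwe type (see \cite{FG} for the fractional setting) in which the bubbles are the functions $w_z$. We include the proof.

A \emph{frame} is a sequence of maps $\Xi_k(y)=\exp_{x_k}(\eps_ky)$ with $\eps_k\to0$, where $T_{x_k}M$ is identified isometrically with $\RR^n$. The maps are defined for $\eps_k|y|$ less than half the injectivity radius. For $f$ on $M$ and $\varphi$ on $\RR^n$ put
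\[
D_kf=\eps_k^a\,f\circ\Xi_k,\qquad T_k\varphi=\eps_k^{-a}\,\varphi\circ\Xi_k^{-1},
\]
both extended by zero. These operators are uniformly bounded on $L^{N+1}$. A bounded sequence $f_k$ in $L^{N+1}(M)$ has \emph{profile} $\hat f$ in the frame if $D_kf_k\rightharpoonup\hat f$ in $L^{N+1}(\RR^n)$. Two frames are \emph{orthogonal} if
\[
\frac{\eps_k}{\eps_k'}+\frac{\eps_k'}{\eps_k}+\frac{d(x_k,x_k')^2}{\eps_k\eps_k'}\to\infty .
\]
If they are not, then along a subsequence $\Xi_k^{-1}\circ\Xi'_k$ converges to a similarity, and the two profiles of a sequence vanish together.

For $\varphi\in L^{N+1}(\RR^n)$, the sequence $T_k\varphi$ tends weakly to zero. It has profile $\varphi$ in its own frame and profile $0$ in any orthogonal frame. A sequence converging in $L^{N+1}(M)$ has only zero profiles. We also use the following fact.

\smallskip
\noindent{\bf(D)} {\sl For pairwise orthogonal frames and $L^{N+1}$ functions $\varphi_0,\dots,\varphi_m$, the functions $\varphi_0,T_k^1\varphi_1,\dots,T_k^m\varphi_m$ on $M$ can be changed by $o(1)$ in $L^{N+1}$ so as to live on disjoint sets.}
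\smallskip

\noindent It suffices to check these statements for bounded functions with compact support. Then two of the supports can meet only if one scale is negligible compared with the other, and deleting the smaller support from the larger costs $o(1)$.

Let $\cE_0$ be the quadratic form of $(-\Delta)^\gamma$ on $\dot H^\gamma(\RR^n)$.

\begin{lemma}\label{prof}
Let $f_k\rightharpoonup\hat f_0$ in $H^\gamma(M)$.
\begin{itemize}
\item[(i)] If $f_k$ has profile $\hat f$ in a frame, then $\hat f\in\dot H^\gamma$ and $D_kf_k\to\hat f$ in $L^\beta_{\rm loc}$ for $\beta<N+1$. Moreover $\cE(f_k,T_k\varphi)\to\cE_0(\hat f,\varphi)$ for $\varphi\in C_c^\infty(\RR^n)$.
\item[(ii)] If $f_k$ has profiles $\hat f_1,\dots,\hat f_m$ in $m\ge0$ pairwise orthogonal frames, then
\[
\liminf\cE(f_k)\ge\cE(\hat f_0)+\sum_{j=1}^m\cE_0(\hat f_j).
\]
\item[(iii)] If $\hat f_0=0$ and $\|f_k\|_{N+1}\not\to0$, then a subsequence has a nonzero profile in some frame.
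\end{itemize}
\end{lemma}

\begin{proof}
(i) By scaling, the Gagliardo seminorm of $D_kf_k$ on any fixed ball is eventually bounded by a constant independent of the ball. With Rellich's theorem this gives the first two assertions.

Let $p_k$ be the symbol of $P$ in normal coordinates at $x_k$. Then $\eps_k^{2\gamma}p_k(\eps_ky,\xi/\eps_k)$ is bounded by $C(1+|\xi|)^{2\gamma}$ and tends to $|\xi|^{2\gamma}$. Hence $\eps_k^{2\gamma}D_kPT_k\varphi\to(-\Delta)^\gamma\varphi$ locally uniformly. Together with the bound on $K$, this gives $|PT_k\varphi|\le C\eps_k^s(\eps_k+d(\cdot,x_k))^{-n-2\gamma}$ on $M$. Consequently
\[
\|PT_k\varphi-\eps_k^{-2\gamma}T_k(-\Delta)^\gamma\varphi\|_{(N+1)/N}\to0 .
\]
This gives the last assertion, and also shows that $T_k\varphi$ is bounded in $H^\gamma$.

(ii) For $\varphi_j\in C_c^\infty$, the sequence $h_k=f_k-\hat f_0-\sum T_k^j\varphi_j$ tends weakly to $0$ in $H^\gamma$. So $\liminf\cE(h_k)\ge0$ by G\aa rding's inequality. By (i),
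\[
\cE(h_k)=\cE(f_k)-\cE(\hat f_0)-\sum_j\big(2\cE_0(\hat f_j,\varphi_j)-\cE_0(\varphi_j)\big)+o(1).
\]
Now let $\varphi_j\to\hat f_j$ in $\dot H^\gamma$.

(iii) G\'erard's theorem \cite{Ge} implies the following. If $h_k$ is bounded in $\dot H^\gamma(\RR^n)$ and does not tend to $0$ in $L^{N+1}$, then for suitable $y_k$ and $\eps_k$ a subsequence of $\eps_k^ah_k(y_k+\eps_k\,\cdot)$ has a nonzero weak limit. Apply this in a chart to $h_k=\psi f_k$, where $\psi$ is a suitable member of a partition of unity. Since $\|h_k\|_{L^2}\to0$, necessarily $\eps_k\to0$, and $y_k$ approaches the support of $\psi$. On the scale $\eps_k$ the change to normal coordinates is asymptotically linear, so we obtain the required frame.
\end{proof}

For $\zeta=(\xi,\lambda)\in\RR^n\times(0,\infty)$ let
\[
B_\zeta(y)=\Big(\frac{2\lambda}{\lambda^2+|y-\xi|^2}\Big)^a,\qquad\int_{\RR^n}B_\zeta^{N+1}=|\Sn| .
\]
By \cite{CLO,Li}, these are exactly the nonzero nonnegative solutions in $\dot H^\gamma$ of $(-\Delta)^\gamma B=\Lambda B^N$. Given a frame, let $w_k(\zeta)$ be the function $w_z$ attached to the point $z=(\Xi_k(\xi),\eps_k\lambda)$ of the collar.

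\begin{lemma}\label{close}
Assume $\Ric_{g_+}\ge-ng_+$. If $\zeta_k\to\zeta$, then $\|w_k(\zeta_k)-T_kB_\zeta\|_{N+1}\to0$.
\end{lemma}

\begin{proof}
Under the map $(y,\eta)\mapsto(\Xi_k(y),\eps_k\eta)$, the metric $g_+$ pulls back to metrics that converge locally uniformly to the hyperbolic metric of the upper half space. Using a hyperbolic geodesic as a competitor in \eqref{wz}, we get
\[
\liminf_kD_kw_k(\zeta_k)(y)\ge\Big(\frac2\eta\,e^{-d_{\mathbb H}(\zeta,(y,\eta))}\Big)^a\qquad\text{for all }\eta>0 .
\]
As $\eta\to0$ the right side tends to $B_\zeta(y)$. Let $h_k=\min(w_k(\zeta_k),T_kB_\zeta)$. Dominated convergence gives $\|T_kB_\zeta-h_k\|_{N+1}\to0$, and so $\int h_k^{N+1}\to|\Sn|$. By the integral bound of Theorem~\ref{sub},
\[
\|w_k(\zeta_k)-h_k\|_{N+1}^{N+1}\le\int w_k(\zeta_k)^{N+1}-\int h_k^{N+1}\le o(1).\qedhere
\]
\end{proof}

In case (a) of Theorem~\ref{loj} we multiply $u_k$ by a constant and assume from now on that $\bar q=\Lambda$. Put $J_*=\frac\gamma n\Lambda|\Sn|$.

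\begin{lemma}\label{decomp}
In the setting of Theorem~\ref{loj}, after passing to a subsequence, there are a solution $\bar u$ of $\cG(\bar u)=0$, which is zero or smooth and positive, $m\ge0$ pairwise orthogonal frames, and functions $B_j=B_{\zeta^j}$ such that
\[
\Big\|u_k-\bar u-\sum_{j=1}^mT_k^jB_j\Big\|_{N+1}\to0,\qquad J_\infty=J(\bar u)+mJ_* .
\]
\end{lemma}

\begin{proof}
In case (b) take $m=0$. In case (a) let $\bar u$ be a weak limit of $u_k$. It solves $\cG(\bar u)=0$, so Lemma~\ref{reg} applies. Test $\cG(u_k)$ against $T_k\varphi$ and use Lemma~\ref{prof}(i). This shows that every nonzero profile of $u_k$ is some $B_\zeta$.

Suppose that profiles $B_1,\dots,B_m$ have been found in pairwise orthogonal frames. The sequence $f_k=u_k-\bar u-\sum w_k^j(\zeta^j)$ is bounded in $H^\gamma$. By Lemma~\ref{close}, it tends weakly to zero and has profile zero in these $m$ frames. If $\|f_k\|_{N+1}\not\to0$, Lemma~\ref{prof}(iii) gives a nonzero profile in a new frame. This frame must be orthogonal to the others, and so the new profile is also a profile of $u_k$. By Lemma~\ref{prof}(ii), $m\Lambda|\Sn|\le\sup\cE(u_k)$, so the process stops. This proves the first assertion.

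The second follows from $J(u_k)=\frac\gamma n\bar q\int u_k^{N+1}+o(1)$ and (D).
\end{proof}

\subsection{Proof of Theorem \ref{loj}}
We work along the subsequence of Lemma~\ref{decomp}, with $k$ large. Steps 1, 3 and 5 are adapted from \cite{B1}. Step 2 avoids differentiating $w_z$ with respect to $z$. Step 4 is where \eqref{key} replaces the positive mass theorem.

\smallskip
\noindent{\sc Step 1: the regular part.}
Let $\bar L=P-N\bar q\,\bar u^{N-1}$. Let $Z$ be the finite dimensional span of its eigenfunctions with eigenvalue $\le0$, and let $\Pi$ be the $L^2$ projection onto $Z$. If $\bar u=0$, we are in case (a) and $Z=\{0\}$. We then put $v_k=0$.

Suppose $\bar u>0$, and fix $\sigma>n/2$. The map $v\mapsto\Pi(v-\bar u)+(1-\Pi)\cG(v)$ is real analytic from a neighbourhood of $\bar u$ in $H^{\sigma+2\gamma}$ to $H^\sigma$. Its derivative at $\bar u$ is invertible. So there is an analytic family $v(\eta)$, for small $\eta\in Z$, with
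\[
v(0)=\bar u,\qquad\Pi(v(\eta)-\bar u)=\eta,\qquad\cG(v(\eta))\in Z .
\]
The gradient of the analytic function $\eta\mapsto J(v(\eta))$ is $\cG(v(\eta))$. Put $v_k=v(\Pi(u_k-\bar u))$. Then $\Pi(u_k-v_k)=0$, and $v_k\to\bar u$ and $\cG(v_k)\to0$ uniformly. The finite dimensional \L ojasiewicz gradient inequality (see \cite{Si}) gives $\theta\in(0,1)$ with
\begin{equation}\label{floj}
J(v_k)-J(\bar u)\le C\|\cG(v_k)\|_2^{1+\theta}.
\end{equation}

\smallskip
\noindent{\sc Step 2: the choice of bubbles.}
Let $Z_{j,0}=B_j$, and let $Z_{j,1},\dots,Z_{j,n+1}$ be the partial derivatives of $B_\zeta$ with respect to $\zeta$ at $\zeta^j$. They are linearly independent and bounded by $CB_j$. For parameters $(\alpha_j,\zeta_j)_{j\le m}$ in a small closed ball around $(1,\zeta^j)_{j\le m}$, consider the $m(n+2)$ numbers
\[
\int_{\RR^n}B_j^{N-1}Z_{j,i}\;D_k^j\Big(u_k-v_k-\sum_{l=1}^m\alpha_lw_k^l(\zeta_l)\Big).
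\]
They are continuous in the parameters, by Theorem~\ref{sub}. By Lemmas~\ref{close} and~\ref{decomp}, they converge uniformly to $\int_{\RR^n}B_j^{N-1}Z_{j,i}(B_j-\alpha_jB_{\zeta_j})$. The limit map vanishes at the centre of the ball. Its Jacobian there is the negative of a Gram matrix, and is invertible. By Brouwer degree, the $k$-th map has a zero $(\alpha_{j,k},\zeta_{j,k})_j$, and these zeros can be chosen to converge to the centre. Put
\[
W_k=\sum_{j=1}^m\alpha_{j,k}w_k^j(\zeta_{j,k}),\qquad V_k=v_k+W_k,\qquad r_k=u_k-V_k .
\]
Then $\|r_k\|_{N+1}\to0$, and
\begin{equation}\label{orth}
\int_{\RR^n}B_j^{N-1}Z_{j,i}\,D_k^jr_k=0\qquad\text{for all }i,j .
\end{equation}
Let $\sigma_k=\int(W_k+W_k^N)$ if $\bar u>0$, and $\sigma_k=0$ if $\bar u=0$. Lemma~\ref{close} implies $\sigma_k\to0$. Since $\Pi r_k=-\Pi W_k$, we also have $\|\Pi r_k\|\le C\sigma_k$.

\smallskip
\noindent{\sc Step 3: convexity between $V_k$ and $u_k$.}
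We claim that for large $k$ and all $\tau\in[0,1]$,
\begin{equation}\label{coer}
\cE(r_k)-N\bar q\int(V_k+\tau r_k)^{N-1}r_k^2\ge c\|r_k\|^2-C\|\Pi r_k\|^2 .
\end{equation}
Note that $V_k+\tau r_k\ge0$, and that the left side is at least $-C\|r_k\|^2$. If the claim fails, then along a subsequence there are $\tau_k$ such that $h_k=r_k/\|r_k\|$ satisfies $\Pi h_k\to0$ and
\begin{equation}\label{contra}
\limsup\Big(\cE(h_k)-N\bar q\int(V_k+\tau_kr_k)^{N-1}h_k^2\Big)\le0 .
\end{equation}
We may assume that $h_k$ has a weak limit $\hat h_0$ and profiles $\hat h_j$ in the $m$ frames. By (D),
\[
(V_k+\tau_kr_k)^{N-1}-\bar u^{N-1}-\sum_j(T_k^jB_j)^{N-1}\to0\quad\text{in }L^\nu .
\]
So, by Lemma~\ref{prof}(i), the integral in \eqref{contra} tends to $\int\bar u^{N-1}\hat h_0^2+\sum_j\int_{\RR^n}B_j^{N-1}\hat h_j^2$. Lemma~\ref{prof}(ii) now gives
\[
\int\hat h_0\bar L\hat h_0+\sum_{j=1}^m\Big(\cE_0(\hat h_j)-N\Lambda\int_{\RR^n}B_j^{N-1}\hat h_j^2\Big)\le0 .
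\]
The first term is positive unless $\hat h_0=0$, because $\Pi\hat h_0=0$. Stereographic projection identifies $(\RR^n,B_j^{2/a}|dy|^2)$ with the punctured round sphere. Under it the functions $Z_{j,i}/B_j$ span the harmonics of degrees $0$ and $1$. By \eqref{orth}, $\hat h_j/B_j$ is orthogonal to these harmonics, and all the other eigenvalues exceed $N\Lambda$. So the $j$-th term is positive unless $\hat h_j=0$.

Thus all the $\hat h_j$ vanish. Then $\|h_k\|_2\to0$ and $\limsup\cE(h_k)\le0$. By G\aa rding's inequality this contradicts $\|h_k\|=1$, and \eqref{coer} follows.

The left side of \eqref{coer} is the second derivative of $\tau\mapsto J(V_k+\tau r_k)$. Taylor's formula at $\tau=1$ therefore gives
\begin{equation}\label{taylor}
J(u_k)\le J(V_k)+C\delta_k\|r_k\|-\frac c2\|r_k\|^2+C\sigma_k^2\le J(V_k)+C\delta_k^2+C\sigma_k^2 .
\end{equation}

\smallskip
\noindent{\sc Step 4: the energy of $V_k$.}
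We claim that
\begin{equation}\label{energy}
J(V_k)\le J(v_k)+mJ_*-c\,\sigma_k .
\end{equation}
This is trivial if $m=0$, so assume that we are in case (a). Write $f_0=v_k$ and $f_j=\alpha_{j,k}w_k^j(\zeta_{j,k})$. For any $\alpha>0$ and $z\in X$, Theorem~\ref{sub} gives
\[
J(\alpha w_z)\le\Lambda\Big(\frac{\alpha^2}2-\frac{\alpha^{N+1}}{N+1}\Big)\int w_z^{N+1}\le\frac\gamma n\Lambda|\Sn| .
\]
So $J(f_j)\le J_*$ for $j\ge1$. Moreover,
\[
\cE(f_i,f_j)\le(1+o(1))\Lambda\int f_i^Nf_j\qquad\text{for all }0\le i,j\le m .
\]
For $i\ge1$ this is \eqref{subsol}. For $i=0$ it holds because either $v_k=0$, or $v_k\ge c$ and $\cG(v_k)\to0$ uniformly.

Next, nonnegative numbers $t_i$ satisfy
\[
\Big(\sum_it_i\Big)^{N+1}-\sum_it_i^{N+1}\ge N\sum_{i\ne j}t_i^Nt_j ,
\]
where the last sum is over ordered pairs. This is an inequality of the kind used by Bahri and Coron \cite{BC}. To prove it, normalize $\sum t_i=1$ and add the inequalities $t_i(1-t_i^N)\ge Nt_i^N(1-t_i)$, which follow from convexity. Combining the last two displays, we get
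\[
J(V_k)-\sum_{i=0}^mJ(f_i)\le\Lambda\Big(\frac12+o(1)-\frac N{N+1}\Big)\sum_{i\ne j}\int f_i^Nf_j .
\]
The coefficient is at most a negative constant, since $N>1$. If $\bar u>0$, the pairs containing the index $0$ contribute at least $c\,\sigma_k$ to the sum. This proves \eqref{energy}.

If $\bar u=0$, then \eqref{taylor} and \eqref{energy} give $J(u_k)\le J_\infty+C\delta_k^2$, and the theorem follows. From now on let $\bar u>0$.

\smallskip
\noindent{\sc Step 5: the gradient at $v_k$.}
We claim that
\begin{equation}\label{grad}
\|\cG(v_k)\|_2\le C(\delta_k+\sigma_k).
\end{equation}
Let $\phi=u_k-v_k=W_k+r_k$ and $\mathcal R=u_k^N-v_k^N-N\bar u^{N-1}\phi$. Since $v_k\to\bar u>0$ uniformly, for each $\eps>0$ and all large $k$ we have $|\mathcal R|\le\eps|\phi|+C_\eps|\phi|^N$. Also
\[
\bar L\phi=\cG(u_k)-\cG(v_k)+\bar q\mathcal R,\qquad\Pi\phi=0,\qquad\cG(v_k)\in Z .
\]
Let $G$ be the operator of order $-2\gamma$ that inverts $\bar L$ on $Z^\perp$ and vanishes on $Z$. Then
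\begin{equation}\label{two}
\phi=G\big(\cG(u_k)+\bar q\mathcal R\big),\qquad\cG(v_k)=\Pi\big(\cG(u_k)+\bar q\mathcal R\big).
\end{equation}
Define $p$ by $\frac1p=\frac1N+\frac1\nu$. Then $p>1$, and $\||h|^N\|_p\le\|h\|_{N+1}^{N-1}\|h\|_N$ by H\"older's inequality. The first identity in \eqref{two} and \eqref{hls} give
\[
\|\phi\|_N\le C\delta_k+C\eps\|\phi\|_N+C_\eps\big(\|W_k\|_N+\|r_k\|_{N+1}^{N-1}\|r_k\|_N\big).
\]
Fix $\eps$ small. Since $\|r_k\|_N\le\|\phi\|_N+\|W_k\|_N$ and $\|r_k\|_{N+1}\to0$, we obtain $\|\phi\|_N\le C(\delta_k+\|W_k\|_N)$. Hence $\|\phi\|_N^N\le C(\delta_k+\sigma_k)$. Because $G$ is bounded on $L^1$, we also have
\[
\|\phi\|_1\le C\delta_k+C\eps\|\phi\|_1+C_\eps\|\phi\|_N^N .
\]
Thus $\|\phi\|_1+\|\mathcal R\|_1\le C(\delta_k+\sigma_k)$. The second identity in \eqref{two} now gives \eqref{grad}.

\smallskip
\noindent{\sc Conclusion.}
Combining \eqref{taylor}, \eqref{energy}, \eqref{floj} and \eqref{grad} with $J_\infty=J(\bar u)+mJ_*$, we find
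\[
J(u_k)-J_\infty\le C\delta_k^{1+\theta}+C\sigma_k^{1+\theta}-c\,\sigma_k .
\]
Since $\sigma_k\to0$, the right side is at most $C\delta_k^{1+\theta}$ for large $k$. This proves Theorem~\ref{loj}, and with it Theorem~\ref{conv}. \qed

\end{document}
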